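\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Row contractions with full spectrum]
{Commuting row contractions with full spectrum and no joint invariant subspaces}
\author{Claude}
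\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Brown, Chevreau, and Pearcy asserts that a contraction whose spectrum is the closed unit disc has a non-trivial invariant subspace. We prove that this theorem fails for commuting row contractions. For each $n\geq 2$, we construct a pure commuting row contraction $T=[T_1,\ldots,T_n]$ whose joint spectrum is the closed unit ball of $\CC^n$ and which has no non-trivial joint invariant subspace. Its characteristic function therefore has no non-trivial regular factorization.

Given any unbounded nondecreasing function $\omega\geq 1$, one can also require that $\|p\|_\infty\leq\|p(T)\|\leq 4\omega(\deg p)\|p\|_\infty$ for all polynomials $p$. We determine all homogeneous commutative constraints under which full spectrum forces an invariant subspace. We also show that invariant subspaces do exist for pure commuting row contractions whose Drury--Arveson functional calculus is isometric.
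\end{abstract}

\maketitle

\section{Introduction}

In the theory of Sz.-Nagy and Foia\c s \cite{SzF}, finding an invariant subspace of a contraction amounts to finding a regular factorization of its characteristic function. Popescu \cite{Po1} extended this correspondence to completely non-coisometric {\it row contractions}. A row contraction is an $n$-tuple $T=[T_1,\ldots,T_n]$ of Hilbert space operators with
$$
T_1T_1^*+\cdots+T_nT_n^*\leq I.
$$
He obtained joint invariant subspaces for several classes of such tuples, and asked how much of the theory carries over to row contractions subject to polynomial constraints \cite{Po2}. The basic constraint is commutativity.

The correspondence does not tell us when a factorization exists, and it is now known that some hypothesis is needed. An operator on Hilbert space without non-trivial invariant subspaces was recently constructed in \cite{Cl}; see Badea \cite{Ba} for an account and for quasinilpotent examples. For a single contraction, the most successful hypothesis is that the spectrum be large. Using the technique of S.~Brown \cite{Br}, Brown, Chevreau, and Pearcy \cite{BCP} proved in 1979 that a contraction has a non-trivial invariant subspace if its spectrum is dominating in the unit disc, and in particular if it is the closed disc.

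Eschmeier \cite{E1} proved the analogue for commuting tuples whose Harte spectrum is dominating in the unit ball $\BB$ of $\CC^n$, under the additional hypothesis that they dilate to a normal tuple with spectrum in the sphere. Further multivariable versions are due to Eschmeier \cite{E2}, Didas \cite{Di}, and Ambrozie and M\"uller \cite{AM}. All of them assume a normal boundary dilation, or at least a von Neumann inequality with respect to the supremum norm. A commuting row contraction need not satisfy such an inequality \cite{Dr}, \cite{Arv}. It does, however, have a dilation theory of its own \cite{MV}, \cite{Arv} and, if it is completely non-unitary, a weak-$*$ continuous functional calculus for the multipliers of the Drury--Arveson space \cite{CD}, \cite{BHM}. In one variable, these are the tools on which \cite{BCP} rests. One might therefore expect the additional hypothesis to be removable.

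The main goal of this paper is to show that it is not. For every $n\geq2$, we construct a pure commuting row contraction $T$ whose Harte and Taylor spectra are equal to $\overline\BB$ and which has no non-trivial joint invariant subspace. Each operator $\zeta_1T_1+\cdots+\zeta_nT_n$, $|\zeta|=1$, is then a contraction to which the theorem of \cite{BCP} applies. The failure of von Neumann's inequality can be made as slow as we please. If $\omega\geq1$ is nondecreasing and unbounded, we can arrange that
$$
\|p\|_\infty\leq \|p(T)\|\leq 4\,\omega(\deg p)\,\|p\|_\infty
$$
for all polynomials $p$. The construction also works on every irreducible homogeneous variety of dimension at least two.

After some preliminaries in Section 2, we prove in Section 3 the result which separates several variables from one (see Theorem \ref{hidden}). Suppose that a nilpotent matrix $y$ commutes with a nilpotent commuting row contraction. After enlarging the space and making a small perturbation within the class of commuting row contractions, one can approximate $y\oplus0$ by the value of a polynomial of arbitrarily small supremum norm. Such a polynomial stays small when new spectrum is added later, at any point of the ball.

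In Section 4, we prove the main result, Theorem \ref{main}. We owe to \cite{Cl}, as presented in \cite[Section 2]{Ba}, the idea of a tower of finite-dimensional spaces in which each space is duplicated, and the averaging argument which excludes invariant subspaces in the limit. Lemma \ref{chain} iterates the device for joining Jordan chains in \cite[Lemma 2.4]{Ba}. We give full proofs of what we need and use no result of these papers.

In Section 5, we draw the consequences. In a scale of multiplier norms running from the Hardy space to the Drury--Arveson space, the Brown--Chevreau--Pearcy theorem holds only at the Hardy end (see Corollary \ref{scale}). For commuting row contractions constrained by a homogeneous ideal, it holds exactly when the variety of the ideal is reducible or is a line (see Corollary \ref{ideal}). Finally, Theorem \ref{positive} gives a condition on norms which, unlike the condition on the spectrum, does produce joint invariant subspaces.

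Our examples have non-compact defect operators. We do not know whether there are examples with compact defect, or with defect of finite rank.

\section{Preliminaries on row contractions and homogeneous varieties}

Throughout, $n\geq2$ is finite, $\cP:=\CC[z_1,\ldots,z_n]$, and $\|p\|_\infty$ is the supremum norm on $\BB$. For an $n$-tuple $T$ on $\cH$, we denote by $\|T\|$ the norm of the row $[T_1\ \cdots\ T_n]$. A row contraction is {\it pure} if, for every $x\in\cH$, the decreasing sequence
$$
\sum_{i_1,\ldots,i_k=1}^n\|T_{i_1}^*\cdots T_{i_k}^*x\|^2,\qquad k=1,2,\ldots,
$$
tends to zero. The Harte spectrum $\sigma_H(T)$ of a commuting tuple consists of the points $\lambda$ such that $\lambda$ is a joint approximate eigenvalue of $T$, or $\bar\lambda$ is one of $T^*$. It is contained in the Taylor spectrum $\sigma(T)$, and
\begin{equation}\label{spec}
|p(\lambda)|\leq\|p(T)\|,\qquad \lambda\in\sigma(T),\ p\in\cP .
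\end{equation}
Taking $p$ linear, we see that $\sigma(T)\subset\overline\BB$ for a commuting row contraction.

By a {\it weight} we mean a sequence $1=\beta_0\leq\beta_1\leq\cdots$ such that
\begin{equation}\label{weight}
\frac{\beta_{k+1}^2}{\beta_k^2}\leq\frac{k+n}{k+1},\qquad k\geq0 .
\end{equation}
Write $f_k$ for the homogeneous part of degree $k$ of a polynomial $f$. Let $H_\beta$ be the completion of $\cP$ in the norm
$$
\|f\|_{H_\beta}^2:=\sum_k\beta_k^2\,\|f_k\|^2_{L^2(\partial\BB)},
$$
where the sphere carries its normalized surface measure. The homogeneous polynomials of degree $k$ in $H_\beta$ have the reproducing kernel
\begin{equation}\label{kernel}
\beta_k^{-2}\binom{k+n-1}{k}\langle z,w\rangle^k .
\end{equation}
The weight $\beta_k=1$ gives the Hardy space, and $\beta_k^2=\binom{k+n-1}{k}$ gives the Drury--Arveson space $H_n^2$. In degree $k+1$, the operator $\sum M_{z_i}M_{z_i}^*$ on $H_\beta$ is the scalar $\frac{k+1}{k+n}\beta_{k+1}^2\beta_k^{-2}$. Thus \eqref{weight} says that $M_z:=[M_{z_1},\ldots,M_{z_n}]$ is a row contraction. For a polynomial $P$ with scalar or matrix coefficients, we set $\|P\|_\beta:=\|P(M_z)\|$. Since evaluations at points of $\BB$ are bounded on $H_\beta$, we have $\|P\|_\infty\leq\|P\|_\beta$.

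\begin{lemma}\label{norms}
\begin{enumerate}
\item[(i)] Given a weight $\beta$, $L\geq1$, and $\varepsilon>0$, there is $m$ such that
$\|pf\|_{H_\beta}\leq(1+\varepsilon)\|p\|_\infty\|f\|_{H_\beta}$
whenever $\deg p\leq L$ and $f$ has no terms of degree less than $m$.
\item[(ii)] If $\omega:\{0,1,\ldots\}\to[1,\infty)$ is nondecreasing and unbounded, there is an unbounded weight $\beta$ such that $\|p\|_\beta\leq2\omega(\deg p)\|p\|_\infty$ for all $p\in\cP$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B$ and $D_i$ multiply the part of degree $k$ by $\beta_k$ and by $\beta_{k+i}/\beta_k-1$, respectively. If $\deg p\leq L$, then $B(pf)=pBf+\sum_{i=1}^Lp_iD_iBf$, and $\|p_i\|_\infty\leq\|p\|_\infty$. For $f$ as in (i), it follows that
\begin{equation}\label{slow}
\|pf\|_{H_\beta}\leq\Big(1+L\sup_{k\geq m}\big(\beta_{k+L}/\beta_k-1\big)\Big)\|p\|_\infty\|f\|_{H_\beta}.
\end{equation}
Together with \eqref{weight}, this proves (i).

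For (ii), put $\beta_0:=1$ and
$$
\beta_{k+1}:=\min\Big\{\beta_k\sqrt{\tfrac{k+2}{k+1}},\ \omega\big(\lceil\sqrt{k+1}\,\rceil\big)\Big\}.
$$
This is an unbounded weight. Fix $L$ and set $\beta'_k:=\max\{\beta_k,\beta_{L^2}\}$. Then $\beta_k\leq\beta_k'\leq\omega(L)\beta_k$ and $\beta'_{k+L}/\beta'_k\leq1+L/(L^2+1)$ for all $k$. The computation leading to \eqref{slow}, applied to $\beta'$ with $m=0$, gives the result.
\end{proof}

From now on, until the end of Section 4, we fix an irreducible homogeneous algebraic variety $\cV\subset\CC^n$ of dimension $d\geq2$, and a weight $\beta$ such that
\begin{equation}\label{growth}
\lim_{k\to\infty}k^{d-n}\beta_k^2=\infty .
\end{equation}
The Drury--Arveson weight satisfies \eqref{growth} for every such $\cV$. If $\cV=\CC^n$, so does every unbounded weight. We denote by $I(\cV)$ the ideal of polynomials vanishing on $\cV$.

After permuting the coordinates, we may assume that $z_1\notin I(\cV)$. Choose a holomorphic parametrization $\eta$ of $\cV\cap\{z_1=1\}$ near a regular point. We take it to be defined near a closed ball $\Omega\subset\CC^{d-1}$ centered at $0$, and bi-Lipschitz on $\Omega$. The range of the map
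\begin{equation}\label{Psi}
\Psi(w_1,\ldots,w_d):=w_1\,\eta(w_2,\ldots,w_d)
\end{equation}
lies in $\cV$ and contains a relatively open subset of $\cV$. By irreducibility, a homogeneous polynomial $p$ belongs to $I(\cV)$ if and only if $p\circ\eta=0$.

\begin{lemma}\label{measure}
There is a probability measure $\mu$, with compact support $\Sigma\subset\cV\cap\partial\BB$, which has the following properties:
\begin{enumerate}
\item[(i)] $z_1$ has no zeros on $\Sigma$;
\item[(ii)] every homogeneous polynomial outside $I(\cV)$ is non-zero $\mu$-a.e.;
\item[(iii)] there is a sequence $\theta_r\downarrow0$ such that
$$
\Big|\int F\bar\varphi\,d\mu\Big|\leq\theta_r\|F\|_{H_\beta}\|\varphi\|_{L^\infty(\mu)}
$$
for all $\varphi\in L^\infty(\mu)$ and all homogeneous polynomials $F$ of degree at least $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu$ be the image of normalized Lebesgue measure on $\Omega$ under $\zeta:=\eta/|\eta|$. Then (i) and (ii) are clear. If $a,b\in\CC^n$ and $a_1=b_1=1$, Lagrange's identity gives $|a|^2|b|^2-|\langle a,b\rangle|^2\geq|a-b|^2$. Hence there is $c>0$ such that
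$$
|\langle\zeta(w),\zeta(w')\rangle|\leq e^{-c|w-w'|^2},\qquad w,w'\in\Omega.
$$
Since $\Omega$ has real dimension $2d-2$, we obtain $\iint|\langle z,w\rangle|^k\,d\mu\,d\mu=O(k^{1-d})$. By \eqref{kernel}, the squared norm of the functional $F\mapsto\int F\bar\varphi\,d\mu$ in degree $k$ is at most
$$
\|\varphi\|_{L^\infty(\mu)}^2\,\beta_k^{-2}\binom{k+n-1}{k}\iint|\langle z,w\rangle|^k\,d\mu\,d\mu
\leq C\,\|\varphi\|_{L^\infty(\mu)}^2\,\beta_k^{-2}k^{n-d}.
$$
Now (iii) follows from \eqref{growth}.
\end{proof}

We also need the theorem of Ryll and Wojtaszczyk \cite{RW}: there is a constant $a>0$, depending only on $n$, such that for every $N\geq1$ some homogeneous polynomial $W$ of degree $N$ satisfies $\|W\|_\infty\leq1$ and $\|W\|_{L^2(\partial\BB)}^2\geq2a$. The average of $\int|W\circ U|^2d\mu$ over the unitary group is $\|W\|^2_{L^2(\partial\BB)}$. Therefore some rotation $W_N$ of $W$ satisfies $\int|W_N|^2d\mu\geq2a$, and consequently
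\begin{equation}\label{RW}
\|W_N\|_\infty\leq1,\qquad \mu\{|W_N|^2\geq a\}\geq a .
\end{equation}

\section{Commutants and polynomials of small supremum norm}

In this section, we show how to approximate a nilpotent element of the commutant by the value of a uniformly small polynomial.

A {\it block} is an $n$-tuple $t$ of commuting nilpotent operators on a non-zero finite-dimensional Hilbert space $\cK$ such that $p(t)=0$ for all $p\in I(\cV)$. Set
$$
c(t):=\sup\{\|P(t)\|:\ P\text{ a matrix polynomial},\ \|P\|_\beta\leq1\}.
$$
We call $t$ {\it admissible} if $\|t\|<1$ and $c(t)<2$. The operator $P(t)$ depends only on the coefficients of $P$ of degree less than $\dim\cK$, and these are bounded by a constant times $\|P\|_\infty$. Hence $c$ is continuous on the set of blocks on $\cK$, and admissibility is an open condition there.

Let $t$ and $t'$ be blocks on $\cK$ and $\cK'\supset\cK$. We say that $t'$ is an {\it $(\varepsilon,L)$-extension} of $t$ if
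\begin{equation}\label{ext}
\begin{gathered}
\|(p(t')-p(t))|_\cK\|\leq\varepsilon,\qquad \|(p(t')^*-p(t)^*)|_\cK\|\leq\varepsilon,\\
\|p(t')\|\leq\max\{\|p(t)\|,1\}+\varepsilon
\end{gathered}
\end{equation}
for all $p\in\cP$ with $\deg p\leq L$ and $\|p\|_\infty\leq1$. An $(\varepsilon',L)$-extension of an $(\varepsilon,L)$-extension is an $(\varepsilon+\varepsilon',L)$-extension.

For $f=\sum z^\alpha\otimes x_\alpha\in\cP\otimes\cK$, we write $f(t):=\sum t^\alpha x_\alpha\in\cK$. Operators on $\cK$ act on $\cP\otimes\cK$ coefficientwise. The following estimate is the only place where \eqref{growth} is used.

\begin{lemma}\label{division}
Let $t$ be a block on $\cK$, and let $y\in B(\cK)$ be nilpotent and commute with $t$. Given $m\geq0$ and $\varepsilon,\delta>0$, there are an integer $N'$ and a homogeneous polynomial $u$ of positive degree, with $\|u\|_\infty\leq\varepsilon$, such that
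$$
\|f(t)\|\leq\delta\,\|z_1^mf\|_{H_\beta\otimes\cK}
$$
for every $f$ in the space
$$
\cJ:=(u-y)(\cP\otimes\cK)+I(\cV)\otimes\cK+(z_1,\ldots,z_n)^{N'}\otimes\cK .
$$
\end{lemma}

\begin{proof}
Put $\nu:=\dim\cK$, so that $y^\nu=0$ and $t^\alpha=0$ for $|\alpha|\geq\nu$. For $N\geq\nu$, let
$$
u:=\varepsilon W_N,\qquad N':=(\nu+1)N,\qquad E:=\{z\in\Sigma:\ |W_N(z)|^2\geq a\}.
$$
Below, $C$ denotes constants which depend neither on $N$ nor on the polynomials $f,g$.

First, we claim that
\begin{equation}\label{remez}
\sup_\Sigma\|g\|^2\leq C\int_E\|g\|^2\,d\mu
\end{equation}
for all homogeneous $g\in\cP\otimes\cK$ of degree less than $\nu$. Otherwise, by \eqref{RW} and finite-dimensional compactness, there would be such a polynomial $g$ with $\sup_\Sigma\|g\|=1$, and sets $E_l$ with $\mu(E_l)\geq a$ and $\int_{E_l}\|g\|^2d\mu\to0$. This is impossible, since $g\neq0$ a.e.\ by Lemma \ref{measure}(ii).

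Now let $f\in\cJ$, and let $(u-y)g$ be its first summand. The ideal $I(\cV)$ is homogeneous. Hence, for $0\leq k<\nu$ and $1\leq j\leq\nu$, we have
$$
f_{k+jN}=u\,g_{k+(j-1)N}-y\,g_{k+jN}\qquad\text{on }\cV .
$$
Multiply by $u^{-j}y^{j-1}$ and add over $j$. The sum telescopes and, since $y^\nu=0$, we obtain
$$
g_k=\sum_{j=1}^\nu u^{-j}y^{j-1}f_{k+jN}\qquad\text{on }E .
$$
Consequently,
$$
\int_E\|g_k\|^2d\mu=\sum_{j=1}^\nu\int_E u^{-j}z_1^{-m}\,\big\langle z_1^mf_{k+jN},\,(y^*)^{j-1}g_k\big\rangle\,d\mu .
$$
The functions $u^{-j}z_1^{-m}$ are bounded on $E$, uniformly in $N$. Each $z_1^mf_{k+jN}$ is a homogeneous part of $z_1^mf$ of degree at least $N$. Applying Lemma \ref{measure}(iii) in each coordinate of $\cK$, we get
$$
\int_E\|g_k\|^2d\mu\leq C\theta_N\|z_1^mf\|_{H_\beta\otimes\cK}\,\sup_\Sigma\|g_k\| .
$$
By \eqref{remez}, it follows that $\sup_\Sigma\|g_k\|\leq C\theta_N\|z_1^mf\|_{H_\beta\otimes\cK}$.

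By Lemma \ref{measure}(ii), the vector $g(t)$ is a linear function of the restrictions of $g_0,\ldots,g_{\nu-1}$ to $\Sigma$. Also $f(t)=-y\,g(t)$, because $u(t)=0$. Therefore
$$
\|f(t)\|\leq C\theta_N\|z_1^mf\|_{H_\beta\otimes\cK},
$$
and it remains to take $N$ large.
\end{proof}

The main result of this section is the following.

\begin{theorem}\label{hidden}
Let $t$ be an admissible block on $\cK$, and let $y\in B(\cK)$ be nilpotent and commute with $t$. For any $\varepsilon>0$ and $L\geq1$, there are an admissible $(\varepsilon,L)$-extension $t'$ of $t$ and a polynomial $u$ such that
$$
u(0)=0,\qquad\|u\|_\infty\leq\varepsilon,\qquad\|u(t')-y\oplus0\|\leq\varepsilon .
$$
\end{theorem}

\begin{proof}
Since $y$ is nilpotent, there is a second Hilbert space norm on $\cK$ for which $y$ has norm at most $\varepsilon/2$. Denote the resulting space by $\cK_y$. Let $m$ be given by Lemma \ref{norms}(i) for $L$ and $\varepsilon/2$. Fix $\delta\in(0,\frac12)$, to be specified later. Let $\cL$ be the completion of $\cP\otimes\cK$ in the norm
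$$
\|f\|_\cL:=\rho\,\|z_1^mf\|_{H_\beta\otimes\cK_y},
$$
where $\rho>0$ is so small that $\|1\otimes x\|_\cL\leq\delta\|x\|$ for $x\in\cK$. On $\cK\oplus\cL$, consider the commuting operators
$$
X_i:=t_i\oplus M_{z_i},\qquad Y:=y\oplus y .
$$
The tuple $M_z$ on $\cL$ is unitarily equivalent to the restriction of $M_z\otimes I$ to an invariant subspace of $H_\beta\otimes\cK_y$ which has no terms of degree less than $m$. Hence $X$ is a row contraction, $\|P(X)\|\leq c(t)\|P\|_\beta$ for all matrix polynomials, and
\begin{equation}\label{pX}
\|p(X)\|\leq\max\{\|p(t)\|,1+\varepsilon/2\}\quad\text{if }\deg p\leq L,\ \|p\|_\infty\leq1 .
\end{equation}
Moreover, $\|Y-y\oplus0\|\leq\varepsilon/2$.

By Lemma \ref{division}, we can choose $u$ and $\cJ$ so that $\|u\|_\infty\leq\varepsilon$ and
\begin{equation}\label{small}
\|f(t)\|\leq\delta\|f\|_\cL,\qquad f\in\cJ .
\end{equation}
Define $\Gamma f:=f(t)\oplus f$ for $f\in\cP\otimes\cK$. Then $\Gamma(z_if)=X_i\Gamma f$ and $\Gamma(yf)=Y\Gamma f$. Thus the subspaces
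$$
\cG:=\overline{\Gamma(\cP\otimes\cK)}\quad\text{and}\quad\cG_0:=\overline{\Gamma\cJ}
$$
are invariant under $X_1,\ldots,X_n,Y$. Compression to $\cK':=\cG\ominus\cG_0$ is therefore multiplicative on the algebra which these operators generate. Let $t'$ and $y'$ be the compressions of $X$ and $Y$. The definition of $\cJ$ shows that $\cK'$ is finite-dimensional, that $t'$ is nilpotent and annihilated by $I(\cV)$, and that $u(t')=y'$. In addition, $\|t'\|\leq1$ and $c(t')\leq c(t)$.

Next, we show that $\cK$ is almost contained in $\cK'$. Let $x\in\cK$ be a unit vector. Its distance to $\cG$ is at most $\|1\otimes x\|_\cL\leq\delta$. By \eqref{small}, its projection onto $\cG_0$ has norm at most $\delta$. Hence $\|x-P_{\cK'}x\|\leq2\delta$. The polar decomposition of $P_{\cK'}|_\cK$ then provides an isometry $J:\cK\to\cK'$ such that $\|Jx-x\|\leq4\delta\|x\|$.

If $Z=Z_1\oplus Z_2$ acts on $\cK\oplus\cL$ and $Z'$ is its compression to $\cK'$, it follows that
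$$
\|Z'J-JZ_1\|\leq8\delta\|Z\| .
$$
We apply this to $Z=p(X)$ and $Z=p(X)^*$, with $p$ as in \eqref{pX}. Their norms are bounded independently of $p$ and $\delta$. Similarly, we have
$$
\|y'-JyJ^*\|\leq\varepsilon/2+8\delta\|y\|.
$$
Identify $\cK$ with $J\cK$. For $\delta$ small, the inequalities \eqref{ext} and $\|u(t')-y\oplus0\|\leq\varepsilon$ hold with $3\varepsilon/4$ in place of $\varepsilon$. Since $\cV$ is homogeneous, $rt'$ is an admissible block for $0<r<1$. Replacing $t'$ by $rt'$, with $r$ close to $1$, completes the proof.
\end{proof}

\section{Row contractions without joint invariant subspaces}

In this section, we construct a tower of admissible blocks and prove that its limit has no non-trivial joint invariant subspace. The first step produces the operator $y$ to which Theorem \ref{hidden} will be applied.

\begin{lemma}\label{chain}
Let $t$ be a block on $\cK$. There is a finite-dimensional Hilbert space $\cM$ with the following property. For every $\delta>0$, there are a block $\tilde t$, an $n$-tuple $t^+$, and a nilpotent operator $s$, all acting on $(\cK\oplus\cM)\oplus(\cK\oplus\cM)$, such that:
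\begin{enumerate}
\item[(i)] the entries of $\tilde t$ and $t^+$ are polynomials in $s$ without constant term;
\item[(ii)] $\|\tilde t-(t\oplus0)\oplus(t\oplus0)\|<\delta$ and $\|t^+-(t\oplus0)\oplus(0\oplus0)\|<\delta$;
\item[(iii)] if a vector $\xi$ has a non-zero component in the first copy of $\cK\oplus\cM$, then the span of $s\xi,s^2\xi,\ldots$ contains the second copy.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\nu:=\dim\cK$. By finite dimensionality, there is $D>\nu$ such that a homogeneous polynomial $p$ of degree less than $\nu$ lies in $I(\cV)$ whenever $p\circ\eta$ vanishes to order $D$ at $0$. Consider the $r:=d+n$ variables $x=(w_1,\ldots,w_d,v_1,\ldots,v_n)$ and the spaces
$$
\Lambda:=\CC[x_1,\ldots,x_r]/(x_1^D,\ldots,x_r^D),\qquad\cF:=\Lambda\otimes\cK .
$$
With $\Psi$ as in \eqref{Psi}, multiplication by $(\Psi(w),v)$ is a commuting nilpotent $2n$-tuple on $\cF$.

Let $b=t$ or $b=0$. We claim that if $p$ is a polynomial in $2n$ variables and $p(\Psi(w),v)=0$ in $\Lambda$, then $p(t,b)=0$. Write $p=\sum p_{k,\alpha}(z)v^\alpha$, with $p_{k,\alpha}$ homogeneous of degree $k$. Then
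$$
p(\Psi(w),v)=\sum w_1^kv^\alpha\,p_{k,\alpha}(\eta(w_2,\ldots,w_d)).
$$
By the choice of $D$, we have $p_{k,\alpha}\in I(\cV)$ whenever $k,|\alpha|<\nu$. The remaining terms vanish at $(t,b)$ by nilpotency, which proves the claim.

Thus $p(\Psi(w),v)\otimes\xi\mapsto p(t,b)\xi$ is a well-defined intertwining map from an invariant subspace of $\cF$ onto $\cK$. It follows that $(\Psi(w),v)$ has a $3\times3$ block triangular form with middle diagonal entry $(t,b)$. The other two diagonal entries are commuting nilpotent tuples. They are strictly triangular in suitable bases, and so are similar to tuples of arbitrarily small norm. Rescaling the three summands then makes the off-diagonal entries small as well.

Take $\cM$ of dimension $\dim\cF-\nu$. We have found invertible maps $G_\pm:\cF\to\cK\oplus\cM$ which carry $(\Psi(w),v)$ as close as we wish to $(t\oplus0,t\oplus0)$ and to $(t\oplus0,0)$, respectively. Fix them so that, with $G:=G_+\oplus G_-$, the tuples $G\Psi(w)G^{-1}$ and $GvG^{-1}$ satisfy (ii). Here $w$ and $v$ act on $\cF\oplus\cF$.

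We now approximate $x_1,\ldots,x_r$ by multiples of powers of a single operator. Let $e_0,\ldots,e_{2\nu-1}$ consist of a basis of $\cK\oplus0$ followed by a basis of $0\oplus\cK$. Enumerate the resulting basis of $\cF\oplus\cF$ as
$$
f_l:=x_1^{\alpha_1}\cdots x_r^{\alpha_r}\otimes e_{\alpha_{r+1}},\qquad l=\sum_{j=1}^{r+1}\alpha_jD^{j-1}.
$$
For $\tau>0$, put $\tau_j:=\tau^{(2D)^j}$ and $\lambda_l:=\prod_{j=1}^{r+1}\tau_j^{\alpha_j}$. Let $s_\tau f_l:=(\lambda_{l+1}/\lambda_l)f_{l+1}$, the last basis vector being sent to $0$, and set
$$
x_j':=\tau_j^{-1}s_\tau^{D^{j-1}},\qquad j=1,\ldots,r.
$$
If $\alpha_j<D-1$, then $x_j'f_l=x_jf_l$. If $\alpha_j=D-1$, then $x_jf_l=0$. In this case either $x_j'f_l=0$, or the addition of $D^{j-1}$ to $l$ produces a carry which stops at a position $k>j$, and
$$
x_j'f_l=\frac{\tau_k}{\tau_j(\tau_j\cdots\tau_{k-1})^{D-1}}\,f_{l+D^{j-1}} .
$$
The coefficient is a positive power of $\tau$. Hence $x'=(w',v')$ tends to $(w,v)$ as $\tau\to0$.

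On commuting nilpotent tuples acting on $\cF\oplus\cF$, the power series $\Psi$ agrees with a fixed Taylor polynomial. Therefore $\Psi(w')\to\Psi(w)$. Also, $\Psi(w')$ is annihilated by $I(\cV)$. For $\tau$ small,
$$
s:=Gs_\tau G^{-1},\qquad\tilde t:=G\Psi(w')G^{-1},\qquad t^+:=Gv'G^{-1}
$$
satisfy (i) and (ii). Finally, if $l$ is the index of the first non-zero coordinate of $\xi\in\cF\oplus\cF$, then $s_\tau\xi,s_\tau^2\xi,\ldots$ have the same span as $f_{l+1},f_{l+2},\ldots$. This gives (iii).
\end{proof}

For a block $t$, consider the compact set
$$
\cA(t):=\{p(t):\ p\in\cP,\ p(0)=0,\ \|p(t)\|\leq1\}.
$$
Given a space $\cK'=\cK\oplus\cK\oplus\cM'$, we regard $\cK$ as a subspace of $\cK'$ by means of the isometry $x\mapsto(x,x,0)/\sqrt2$. We define $R_\pm:\cK'\to\cK$ by $R_\pm(x_+,x_-,x_0):=\sqrt2\,x_\pm$. Then
\begin{equation}\label{R}
R_\pm|_\cK=I_\cK,\qquad\tfrac12\big(\|R_+v\|^2+\|R_-v\|^2\big)\leq\|v\|^2,\quad v\in\cK' .
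\end{equation}

\begin{proposition}\label{step}
Let $t$ be an admissible block on $\cK$, $\varepsilon>0$, and $L\geq1$. Then $t$ has an admissible $(\varepsilon,L)$-extension $t'$, on a space $\cK'=\cK\oplus\cK\oplus\cM'$, with the following properties.
\begin{enumerate}
\item[(i)] There is a finite set $\cW\subset\cP$ such that $\|p\|_\infty\leq1$ and $p(t')\in\cA(t')$ for all $p\in\cW$, and such that for any $A_+,A_-\in\cA(t)$ some $p\in\cW$ satisfies
$$
\|p(t')-A_+\oplus A_-\oplus0\|\leq\varepsilon .
$$
\item[(ii)] There is $\gamma>0$ such that, whenever $v,w\in\cK'$ satisfy $\|v\|,\|w\|\leq2$ and $\|R_+v\|,\|R_-w\|\geq\frac12$, we have $\re\langle Av,w\rangle\geq\gamma$ for some $A\in\cA(t')$.
\item[(iii)] For each $\lambda\in\cV\cap\overline\BB$, there is a unit vector $x\in\cK'$ such that $\|(t_i'-\lambda_i)x\|\leq\varepsilon$ and $\|(t_i'-\lambda_i)^*x\|\leq\varepsilon$ for $i=1,\ldots,n$.
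\end{enumerate}
\end{proposition}

\begin{proof}
Choose finitely many polynomials $p_j$, with $p_j(0)=0$ and $\|p_j(t)\|<1$, such that the operators $p_j(t)$ are $\varepsilon/3$-dense in $\cA(t)$. Apply Lemma \ref{chain}, and write the space as $\widetilde\cK=\cK\oplus\cK\oplus(\cM\oplus\cM)$. If $\delta$ is small enough, then $\tilde t$ is an admissible $(\varepsilon/2,L)$-extension of $t$, and each operator
$$
p_j(t^+)+p_k(\tilde t-t^+)
$$
has norm less than $1$ and lies within $\varepsilon/3$ of $p_j(t)\oplus p_k(t)\oplus0$. These operators have the form $q(s)$, where $q$ runs over a finite set $Q_1$ of one-variable polynomials vanishing at $0$.

The pairs $v,w\in\widetilde\cK$ which satisfy the inequalities in (ii) form a compact set. For each of them, Lemma \ref{chain}(iii) gives a polynomial $q$ with $q(0)=0$ and $\re\langle q(s)v,w\rangle>1$. By compactness, $q$ can be taken from a finite set $Q_2$.

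Let $S$ be a nilpotent Jordan cell, so large that $\|(S-I)x\|$ and $\|(S^*-I)x\|$ are at most $\varepsilon/4$ for the unit vector $x$ with equal coordinates. Let $e$ be the direct sum of the tuples $[\zeta_1S,\ldots,\zeta_nS]$, where $\zeta$ runs over a finite subset of $\cV\cap\BB$ which is $\varepsilon/4$-dense in $\cV\cap\overline\BB$. By the one-variable von Neumann inequality, $\|P(e)\|\leq\|P\|_\infty$ for all matrix polynomials. Hence $\tilde t\oplus e$ is an admissible $(\varepsilon/2,L)$-extension of $t$.

Apply Theorem \ref{hidden} to $\tilde t\oplus e$ and $y:=s\oplus0$, with $L$ and a number $\varepsilon'\leq\varepsilon/2$. We obtain a polynomial $u$ and an admissible $(\varepsilon,L)$-extension $t'$ of $t$, which satisfies (iii). For $q\in Q_1\cup Q_2$, the polynomial $q\circ u$ vanishes at $0$, and both
$$
\|q\circ u\|_\infty\quad\text{and}\quad\|(q\circ u)(t')-q(s)\oplus0\|
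$$
tend to $0$ with $\varepsilon'$. For $\varepsilon'$ small, (i) therefore holds with $\cW:=\{q\circ u:\ q\in Q_1\}$.

If $v,w\in\cK'$ satisfy the inequalities in (ii), so do their projections onto $\widetilde\cK$. For $\varepsilon'$ small, it follows that $\re\langle(q\circ u)(t')v,w\rangle\geq\frac12$ for some $q\in Q_2$. Dividing by the largest of the norms $\|(q\circ u)(t')\|$, $q\in Q_2$, we obtain (ii).
\end{proof}

We can now prove the main result of the paper.

\begin{theorem}\label{main}
Let $\cV\subset\CC^n$ be an irreducible homogeneous variety of dimension $d\geq2$, and let $\beta$ be a weight such that $k^{d-n}\beta_k^2\to\infty$. Then there is a pure commuting row contraction $T=[T_1,\ldots,T_n]$, on a separable infinite-dimensional Hilbert space $\cH$, such that:
\begin{enumerate}
\item[(i)] $p(T)=0$ for all $p\in I(\cV)$;
\item[(ii)] $\|P(T)\|\leq2\|P\|_\beta$ for all matrix polynomials $P$;
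\item[(iii)] for each $\lambda\in\cV\cap\overline\BB$, there are unit vectors $x_k$ with $(T_i-\lambda_i)x_k\to0$ and $(T_i-\lambda_i)^*x_k\to0$ for all $i$, and
$$
\sigma_H(T)=\sigma(T)=\cV\cap\overline\BB;
$$
\item[(iv)] the only closed subspaces invariant under $T_1,\ldots,T_n$ are $\{0\}$ and $\cH$.
\end{enumerate}
\end{theorem}

\begin{proof}
{\bf Part I.} Start with $t^{(0)}:=0$ on $\cK_0:=\CC$. For $k\geq1$, apply Proposition \ref{step} to $t^{(k-1)}$, with parameters $\varepsilon_k$ and $L_k$. This gives a block $t^{(k)}$ on $\cK_k\supset\cK_{k-1}$, a finite set $\cW_k$, and a number $\gamma_k>0$. Put $\nu_k:=\dim\cK_k\geq2^k$. We choose the parameters inductively so that $(L_k)$ increases, $L_{k+1}$ exceeds $\nu_k$ and the degrees of all polynomials in $\cW_k$, and
$$
\delta_k:=\sum_{j>k}\varepsilon_j\leq\min\{\gamma_k/4,\ n^{-\nu_k}\},\qquad k\geq1 .
$$
For the last condition, it suffices to take $\varepsilon_j\leq2^{k-j}\min\{\gamma_k/4,n^{-\nu_k}\}$ for all $1\leq k<j$.

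Let $\cH$ be the completion of $\bigcup\cK_k$, and let $P_k$ be the projection onto $\cK_k$. By \eqref{ext}, the contractions $t_i^{(k)}P_k$ converge $*$-strongly to operators $T_i$. Hence $p(t^{(k)})P_k\to p(T)$ $*$-strongly for every polynomial $p$. Thus $T$ is a commuting row contraction which satisfies (i) and (ii). Moreover, if $\deg p\leq L_{k+1}$ and $\|p\|_\infty\leq1$, then
\begin{equation}\label{limit}
\begin{gathered}
\|(p(T)-p(t^{(k)}))|_{\cK_k}\|\leq\delta_k,\qquad\|(p(T)^*-p(t^{(k)})^*)|_{\cK_k}\|\leq\delta_k,\\
\|p(T)\|\leq\max\{\|p(t^{(k)})\|,1\}+\delta_k .
\end{gathered}
\end{equation}

Taking $p=z_i$ and using Proposition \ref{step}(iii), we obtain the vectors required in (iii). The inclusion $\sigma(T)\subset\cV\cap\overline\BB$ follows from (i) and \eqref{spec}. Monomials of degree $\nu_k$ vanish at $t^{(k)}$, so \eqref{limit} also gives
$$
\sum_{i_1,\ldots,i_{\nu_k}=1}^n\|T_{i_1}^*\cdots T_{i_{\nu_k}}^*x\|^2\leq n^{\nu_k}\delta_k^2\|x\|^2\leq n^{-\nu_k}\|x\|^2,\qquad x\in\cK_k .
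$$
Since $\bigcup\cK_k$ is dense in $\cH$, the row contraction $T$ is pure.

{\bf Part II.} We prove (iv) by the averaging argument of \cite{Cl} (see \cite[Lemma 2.3]{Ba}). For $v,w\in\cK_N$, set
$$
\Phi_N(v,w):=\max_{A\in\cA(t^{(N)})}\re\langle Av,w\rangle\geq0 .
$$
Proposition \ref{step}(i) shows that
\begin{equation}\label{one}
\begin{split}
\Phi_N(v,w)&\geq\max_{p\in\cW_N}\re\langle p(t^{(N)})v,w\rangle\\
&\geq\tfrac12\sum_{\pm}\Phi_{N-1}(R_\pm v,R_\pm w)-\varepsilon_N\|v\|\|w\| .
\end{split}
\end{equation}
Let $N>k$. For a string $\pi$ of $N-k$ signs, let $R_\pi:\cK_N\to\cK_k$ be the corresponding product of the maps $R_\pm$, and let $\mathbb E$ denote the average over all such strings. By \eqref{R}, each $R_\pi$ is the identity on $\cK_k$, and $\mathbb E\|R_\pi v\|^2\leq\|v\|^2$. Iterating \eqref{one} and applying the Cauchy--Schwarz inequality to the error terms, we obtain
\begin{equation}\label{many}
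\max_{p\in\cW_N}\re\langle p(t^{(N)})v,w\rangle\geq\mathbb E\,\Phi_k(R_\pi v,R_\pi w)-\delta_k\|v\|\|w\| .
\end{equation}

Now let $x,x'\in\cH$ be unit vectors. Fix $k\geq1$ and unit vectors $b,b'\in\cK_{k-1}$ such that $\|x-b\|,\|x'-b'\|\leq\frac18$. For $N>k$, put $v:=P_Nx$ and $w:=P_Nx'$. Then
$$
\mathbb E\|R_\pi v-b\|^2\leq\tfrac1{64},\qquad\mathbb E\|R_\pi w-b'\|^2\leq\tfrac1{64} .
$$
Hence, for at least half of the strings $\pi$, both $\|R_\pi v-b\|$ and $\|R_\pi w-b'\|$ are less than $\frac14$. For these strings, $R_\pi v$ and $R_\pi w$ have norm at most $2$. Since $R_+b=b$ and $R_-b'=b'$, we also have
$$
\|R_+R_\pi v\|,\ \|R_-R_\pi w\|\geq1-\tfrac{\sqrt2}4>\tfrac12 .
$$
Thus $\Phi_k(R_\pi v,R_\pi w)\geq\gamma_k$, by Proposition \ref{step}(ii). According to \eqref{many}, there is $p\in\cW_N$ such that
$$
\re\langle p(t^{(N)})v,w\rangle\geq\gamma_k/2-\delta_k\geq\gamma_k/4 .
$$
We have $\|p(t^{(N)})\|\leq1$ and $\|p\|_\infty\leq1$. The second of these bounds, which came from Theorem \ref{hidden}, allows us to apply \eqref{limit}. We deduce that $\|p(T)\|\leq2$ and
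$$
\re\langle p(T)x,x'\rangle\geq\gamma_k/4-\delta_N-2\|x-P_Nx\|-2\|x'-P_Nx'\| .
$$
Since $k$ is fixed, the right side is positive for large $N$.

Therefore no unit vector $x'$ is orthogonal to the invariant subspace generated by a unit vector $x$. The proof is complete.
\end{proof}

\section{Spectra, functional calculus, and joint invariant subspaces}

In this section, we compare Theorem \ref{main} with conditions which guarantee the existence of joint invariant subspaces. We begin with the case $\cV=\CC^n$.

\begin{corollary}\label{ball}
Let $n\geq2$ and let $\omega:\{0,1,\ldots\}\to[1,\infty)$ be nondecreasing and unbounded. There is a pure commuting row contraction $T=[T_1,\ldots,T_n]$ without non-trivial joint invariant subspaces such that $\sigma_H(T)=\sigma(T)=\overline\BB$ and
$$
\|p\|_\infty\leq\|p(T)\|\leq4\,\omega(\deg p)\|p\|_\infty,\qquad p\in\cP .
$$
Its characteristic function $\Theta_T$ is an inner multi-analytic operator with no non-trivial regular factorization. In particular, if $\Theta_T=\Theta_2\Theta_1$ with inner factors, then one of them is a unitary constant.
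\end{corollary}

\begin{proof}
Apply Theorem \ref{main} with $\cV=\CC^n$ and the weight of Lemma \ref{norms}(ii). The lower bound is \eqref{spec}. By \cite[Theorem 3.7]{Po1}, a completely non-coisometric row contraction on a separable space has a non-trivial joint invariant subspace exactly when its characteristic function has a non-trivial regular factorization. In the pure case, this function is inner, and its regular factorizations are those with inner factors \cite[Corollary 4.5]{Po1}.
\end{proof}

The adjoint tuple has the same spectrum and no non-trivial joint invariant subspace. Thus there is also a counterexample among the commuting tuples with $T_1^*T_1+\cdots+T_n^*T_n\leq I$, which are the spherical contractions of \cite{E1}.

Recall that $T$ has a {\it spherical dilation} if $p(T)=P_\cH\,p(U)|_\cH$ for all $p\in\cP$, where $U$ is a commuting normal tuple with spectrum in $\partial\BB$. Eschmeier's theorem \cite{E1} implies that such a tuple has a non-trivial joint invariant subspace when $\sigma_H(T)=\overline\BB$. Together with Theorem \ref{main}, this gives an exact dichotomy.

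\begin{corollary}\label{scale}
For $n\geq2$ and a weight $\beta$, the following are equivalent:
\begin{enumerate}
\item[(i)] every commuting $n$-tuple $T$ with $\sigma_H(T)=\overline\BB$, which satisfies $\|P(T)\|\leq C\|P\|_\beta$ for some $C$ and all matrix polynomials $P$, has a non-trivial joint invariant subspace;
\item[(ii)] $\beta$ is bounded, that is, $H_\beta$ is the Hardy space with an equivalent norm.
\end{enumerate}
In particular, for the space with reproducing kernel $(1-\langle z,w\rangle)^{-r}$, $1\leq r\leq n$, statement {\rm(i)} holds if and only if $r=n$.
\end{corollary}

\begin{proof}
If $\beta$ is unbounded, (i) fails by Theorem \ref{main}. If $\beta$ is bounded, a tuple as in (i) defines a completely bounded representation of the ball algebra. By Paulsen's similarity theorem, this representation is similar to a completely contractive one. By Arveson's dilation theorem, the latter has a spherical dilation (see \cite{Pa} for both results). Eschmeier's theorem now applies.
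\end{proof}

Next, we consider constrained row contractions.

\begin{corollary}\label{ideal}
Let $\mathcal I\subset\cP$ be a homogeneous ideal whose zero set $\cV$ has positive dimension. The following are equivalent:
\begin{enumerate}
\item[(i)] every commuting row contraction $T$ annihilated by $\mathcal I$, with $\sigma_H(T)=\cV\cap\overline\BB$, has a non-trivial joint invariant subspace;
\item[(ii)] $\cV$ is reducible, or $\cV$ is a complex line.
\end{enumerate}
\end{corollary}

\begin{proof}
If (ii) fails, then $\cV$ is irreducible of dimension at least two, and Theorem \ref{main} applies with the Drury--Arveson weight.

Conversely, suppose that $T$ is as in (i) and has no non-trivial joint invariant subspace. Each $\ker p(T)$ is invariant, so $p(T)$ is either zero or injective. Hence the ideal $\{p:\ p(T)=0\}$ is prime. It contains $\mathcal I$, and therefore $I(\cV)$, and it is contained in $I(\cV)$ by \eqref{spec}. Thus $\cV$ is irreducible. If $\cV=\CC\zeta$ with $|\zeta|=1$, then $T_i=\zeta_iA$, where $A$ is a contraction whose spectrum is the closed unit disc. Such a contraction has a non-trivial invariant subspace \cite{BCP}, which is a contradiction. So (ii) fails.
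\end{proof}

For a contraction whose spectrum is the closed disc, the polynomial calculus is isometric. For row contractions, full spectrum is much weaker than isometry with respect to the Drury--Arveson multiplier norm. We close by showing that the stronger condition is sufficient in the pure case. The second half of the proof is the usual iteration of S.~Brown \cite{Br}.

\begin{theorem}\label{positive}
Let $T=[T_1,\ldots,T_n]$, $n\geq2$, be a pure commuting row contraction. Suppose that, for infinitely many $k$, the norm $\|(T_1\cdots T_n)^k\|$ equals the multiplier norm of $(z_1\cdots z_n)^k$ on $H_n^2$. Then $T$ has a non-trivial joint invariant subspace.
\end{theorem}

\begin{proof}
By \cite{MV}, \cite{Arv}, we may assume that $T$ is the compression of $M_z\otimes I$ to a subspace $\cH\subset H_n^2\otimes\cD$ which is invariant under the operators $M_{z_i}^*\otimes I$. In $H^2_n$, we have $\|z^\alpha\|^2=1/N(\alpha)$, where $N(\alpha):=|\alpha|!/\alpha!$ is the number of words in which each letter $i$ occurs $\alpha_i$ times.

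Let $k\geq1$ be as in the hypothesis, $\kappa:=(k,\ldots,k)$, and $p:=z^\kappa$. The operator $M_p^*M_p$ is diagonal, with eigenvalues $N(\alpha)/N(\alpha+\kappa)$. For $\alpha\neq0$, concatenation of words is injective but not surjective, so $N(\alpha)N(\kappa)<N(\alpha+\kappa)$. Moreover,
$$
\limsup_{|\alpha|\to\infty}\frac{N(\alpha)}{N(\alpha+\kappa)}=\limsup_{|\alpha|\to\infty}\prod_{i=1}^n\Big(\frac{\alpha_i}{|\alpha|}\Big)^k\leq n^{-nk}<\frac1{N(\kappa)} .
$$
Thus $\|M_p\|^2=1/N(\kappa)$ is an isolated eigenvalue of $M_p^*M_p$, and its eigenspace consists of the constants. Also $\|p(T)\|>n^{-nk/2}=\|p\|_\infty$, so $\dim\cH>1$.

Choose unit vectors $x_j\in\cH$ with $\|P_\cH(px_j)\|\to\|M_p\|$. Then there are unit vectors $\xi_j\in\cD$ such that $x_j-1\otimes\xi_j\to0$ and $\operatorname{dist}(p\otimes\xi_j,\cH)\to0$. Applying the adjoint shifts, we get $\operatorname{dist}(z^\alpha\otimes\xi_j,\cH)\to0$ for all $\alpha\leq\kappa$. Since $k$ can be arbitrarily large, a diagonal choice gives unit vectors $\xi_j$ such that
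\begin{equation}\label{copies}
\operatorname{dist}(f\otimes\xi_j,\cH)\to0,\qquad f\in H_n^2 .
\end{equation}
We may assume that $\xi_j\to\xi$ weakly. If $\xi\neq0$, then $1\otimes\xi$ lies in $\cH$ and is annihilated by each $T_i^*$. Its orthogonal complement in $\cH$ is then a non-trivial joint invariant subspace.

Suppose that $\xi=0$. For vectors $x,y$, let $[x,y]$ be the functional $\varphi\mapsto\langle\varphi x,y\rangle$ on the multiplier algebra of $H_n^2$. For $x\in H_n^2\otimes\cD$, we have $\|(I\otimes\xi_j^*)x\|\to0$. Therefore
\begin{equation}\label{vanish}
\|[x,f\otimes\xi_j]\|\to0,\qquad\|[f\otimes\xi_j,x]\|\to0,\qquad f\in H^2_n .
\end{equation}
Let $x,y\in\cH$ satisfy $\|[x,y]\|<\delta^2$. The multiplier algebra is weak-$*$ closed, so its predual is a quotient of the trace class. Hence there are $f_1,\ldots,f_r,g_1,\ldots,g_r\in H_n^2$ such that
$$
\sum\|f_l\|^2<\delta^2,\qquad\sum\|g_l\|^2<\delta^2,\qquad\Big\|[x,y]-\sum[f_l,g_l]\Big\|<\delta^2/4 .
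$$
Choose $j_1<\cdots<j_r$ successively large, so that the vectors $\xi_{j_l}$ are almost orthonormal, and put
$$
x':=x+P_\cH\sum f_l\otimes\xi_{j_l},\qquad y':=y-P_\cH\sum g_l\otimes\xi_{j_l} .
$$
By \eqref{copies} and \eqref{vanish}, we can arrange that $\|x'-x\|,\|y'-y\|<\delta$ and $\|[x',y']\|<(\delta/2)^2$.

The same two relations provide unit vectors $x,y\in\cH$ with $\|[x,y]\|<\frac1{16}$. Starting from these and iterating, we obtain in the limit non-zero vectors $x,y\in\cH$ with $\langle p(T)x,y\rangle=0$ for all $p\in\cP$. The invariant subspace generated by $x$ is non-trivial, and the proof is complete.
\end{proof}

\end{document}
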